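\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\pf}{\mathfrak{s}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\slf}{\mathfrak{sl}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

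\title[A sharp Paley-Wiener theorem]{A sharp Paley-Wiener theorem for Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The analytic vectors of a Harish-Chandra module are filtered by a radius of analyticity $r$ and by a radius of support $R$. We determine all inclusions between the two filtrations. In either direction the threshold is the curve $\sinh(r/\ell)\sinh(R/\ell)=1$, with a constant $\ell$ that is read off from the associated variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of a connected reductive algebraic group, $K$ a maximal compact subgroup and $\gf=\kf\oplus\pf$ the Cartan decomposition, with a Cartan-Killing norm $\|\cdot\|$. Let $V$ be a Harish-Chandra module and $V^\infty$ its Casselman-Wallach globalization. The space $V^\omega\subset V^\infty$ of analytic vectors has two natural filtrations by Fr\'echet spaces.

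For $r>0$, the space $V_r^\omega$ consists of the vectors whose $K$-orbit map extends holomorphically to $K\exp(i\{X\in\kf\mid\|X\|<r\})$. For $R>0$, let
$$B_R:=\exp(\{Y\in\pf\mid \|Y\|\le R\})K,\qquad V_R^{\min}:=C_R^\infty(G)*V,$$
where $C_R^\infty(G)$ is the space of smooth functions supported in $B_R$. Both families exhaust $V^\omega$. For the second one this is Schmid's theorem on the minimal globalization \cite{S,KaS}, which extends the Helgason conjecture.

Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS} compared the filtrations quantitatively. They call $V_R^{\min}\subset V_r^\omega$ the \emph{geometric inclusion} and $V_r^\omega\subset V_R^{\min}$ the \emph{analytic inclusion}. They pose the determination of the optimal relations between $r$ and $R$ as a problem, open even in real rank one. In this article we solve the problem for every $G$ and every $V$.

The answer involves the associated variety $\Ac(V)$, a closed cone of nilpotent elements in $\pf_\C$. A non-zero nilpotent element $\zeta$ lies in an $\slf_2$-triple $(h,\zeta,f)$ in $\gf_\C$, and we set
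$$\ell(\zeta):=\tfrac12\sqrt{\operatorname{tr}(\ad h)^2}\,.$$
This number depends only on the orbit of $\zeta$, so it takes finitely many values. If $V$ is finite dimensional, all the spaces above are equal to $V$. Otherwise $\Ac(V)\ne\{0\}$, and we define
$$\ell_-=\ell_-(V):=\min_{\Ac(V)\setminus\{0\}}\ell\,,\qquad \ell_+=\ell_+(V):=\max_{\Ac(V)\setminus\{0\}}\ell\,.$$
For $\ell>0$ we put
\begin{equation}\label{psi}
\psi_\ell(R):=\ell\log\coth\frac{R}{2\ell}=\int_R^\infty\frac{dt}{\sinh(t/\ell)}\,.
\end{equation}
This function is decreasing in $R$ and increasing in $\ell$. The equation $r=\psi_\ell(R)$ is equivalent to $\sinh(r/\ell)\sinh(R/\ell)=1$, and hence to $R=\psi_\ell(r)$.

\subsection{Geometric inclusion}
By means of the crown domain, it is shown in \cite[Prop.~1.1]{GKKS} that $V_R^{\min}\subset V_r^\omega$ for $r<Ce^{-cR}$, with constants depending on $G$. The exact range is as follows.

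\begin{theorem}\label{thm geom}
Let $V$ be an infinite dimensional Harish-Chandra module and $r,R>0$. Then
$$V_R^{\min}\subset V_r^\omega\quad\Longleftrightarrow\quad \sinh\frac r{\ell_-}\,\sinh\frac R{\ell_-}\le 1\,.$$
\end{theorem}

For $\gf=\mathfrak{so}(1,n)$ this curve appears in the computation with the crown domain in \cite[App.~A]{GKKS}, where it leads to a sufficient condition.

\subsection{Analytic inclusion}
The main result of \cite{GKKS}, Theorem 1.2 there, gives $V_r^\omega\subset V_R^{\min}$ when $R>R_0$ and $(\log R)^2/R^2<cr$. For small $r$ this requires $R$ to be of order $r^{-1/2}\log(1/r)$. We know of no later improvement. Our main result is:

\begin{theorem}\label{thm main}
Let $V$ be an infinite dimensional Harish-Chandra module and $r,R>0$. Then
$$V_r^\omega\subset V_R^{\min}\quad\Longleftrightarrow\quad \sinh\frac r{\ell_+}\,\sinh\frac R{\ell_+}> 1\,.$$
\end{theorem}

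In both theorems the inclusion is continuous whenever it holds. The critical radius in Theorem \ref{thm main} is
$$R=\psi_{\ell_+}(r)=\ell_+\log\frac{2\ell_+}{r}+O(r^2)\qquad(r\to0).$$
It tends to $0$ as $r\to\infty$, so the restriction $R>R_0$ disappears as well.

For bounds that depend on $G$ only, assume that the restricted root system is non-empty. Let $\beta$ be a longest restricted root, and let $\rho^\vee\in\af\cap[\gf,\gf]$ be the element on which all simple restricted roots take the value $1$.

\begin{cor}\label{cor uniform}
For every Harish-Chandra module $V$ one has
$$V_R^{\min}\subset V_r^\omega\ \text{ if }\ r\le\psi_{1/\|\beta\|}(R),\qquad V_r^\omega\subset V_R^{\min}\ \text{ if }\ R>\psi_{\|\rho^\vee\|}(r).$$
Both conditions are also necessary if $V$ is a spherical principal series module generated by its $K$-fixed vector.
\end{cor}

The corollary is derived in Appendix \ref{app}, which also contains examples.

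We now describe the method. It does not use the Fourier transform on $G/K$, on which \cite{GKKS} is based. By duality, the two inclusions amount to upper and lower bounds on $B_R$ for matrix coefficients of large left $K$-type $\tau$. We record the size of such coefficients as $e^{|\tau|\Phi(R)+o(|\tau|)}$ and call $\Phi$ a profile. The coefficients solve an elliptic system with characteristic variety $\Ac(V)$, and a Carleman estimate turns this into two statements about $\Phi$. First, $\Phi+\psi_{\ell_+}$ is non-increasing. Secondly, $\Phi+\psi_\ell$ obeys the maximum principle for every $\ell>0$. The first statement gives the analytic inclusion, once it is known that $\Phi(\infty)=0$. The second gives a Schwarz lemma, from which we obtain the geometric inclusion and the sharpness of the analytic one.

The fact that $\Phi(\infty)=0$ is a reformulation of Schmid's theorem, which we use as an input. Thus we do not obtain another proof of the Helgason conjecture.

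Several ingredients are taken from earlier work. Lower bounds for matrix coefficients are the basis of the study of smooth globalizations by Bernstein and Kr\"otz \cite{BK}. The polynomial losses that occur there are studied in \cite{BGKKS}, where the dilation by $\rho^\vee$ governs the principal series. The commutator argument in Section \ref{sec carleman} is H\"ormander's \cite[Ch.~VIII]{Ho}. The maximum principle is a relative of Hadamard's three circles theorem and of the monotonicity of the frequency function \cite{GL}. The facts on the moment map in Section \ref{sec AV} go back to Ness and Mumford \cite{N}, Sekiguchi \cite{Se}, and Schmid and Vilonen \cite{SV}.

\section{Preliminaries}

Let $\theta$ be the Cartan involution. As in \cite{GKKS} we fix an $\Ad(G)$-invariant symmetric bilinear form $(\cdot,\cdot)$ on $\gf$ which restricts to the Killing form on $[\gf,\gf]$ and for which $-(\cdot,\theta\,\cdot)$ is an inner product. We extend the form bilinearly to $\gf_\C$ and set $X^*=-\theta\overline X$, $\la X,Y\ra=(X,Y^*)$ and $\|X\|^2=\la X,X\ra$. Then $\ad X^*$ is the adjoint of $\ad X$. We fix a maximal abelian subspace $\af\subset\pf$.

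For $\tau\in\widehat K$ let $|\tau|$ be the norm of a highest weight of $\tau$. The number of $\tau$ with $|\tau|\le L$ grows polynomially in $L$. If $(T_i)$ is an orthonormal basis of $\kf$, then $-\sum T_i^2$ acts on $\tau$ by a scalar $c_\tau$ with $|\tau|^2\le c_\tau\le|\tau|^2+C|\tau|$.

From now on $V$ is an infinite dimensional Harish-Chandra module. We write $V[\tau]$ for its isotypical components and $v_\tau$ for the components of a vector. We fix a generating subspace $V_0$ which is a finite sum of isotypical components, and put $V_n:=\U_n(\gf)V_0$ and $V_{-1}:=0$.

\subsection{A Hilbert globalization}
By Casselman's theorem, $V$ embeds into a representation induced from a finite dimensional representation $E$ of a minimal parabolic subgroup \cite[Cor.~4.2.4]{W}. Let $(\pi,\Hc)$ be the closure of $V$ in the compact model, with the norm of $L^2(K,E)$. Then $K$ acts unitarily, $V^\infty=\Hc^\infty$, and $V$ consists of analytic vectors.

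Each $X\in\gf$ acts as a real vector field on $K$ plus a term of order zero. Hence the formal adjoint of $X^d$ is $(-1)^dX^d$ plus an operator of order at most $d-1$. An operator of order $k$ has norm $O((1+|\tau|)^k)$ on $V[\tau]$. It follows that
\begin{equation}\label{interpol}
\|X^dv\|^2\le\|X^{2d}v\|\,\|v\|+C_{X,d}(1+|\tau|)^{2d-1}\|v\|^2\qquad(v\in V[\tau]).
\end{equation}

\subsection{The two filtrations}
According to \cite[Lemma 4.2]{GKKS}, $V_r^\omega$ is the Fr\'echet space of all $v\in V^\infty$ for which the norms
$$N_{r'}(v):=\sum_{\tau\in\widehat K}e^{r'|\tau|}\|v_\tau\|\qquad(0<r'<r)$$
are finite. The space $V_R^{\min}$ is the image of $C_R^\infty(G)\otimes V_0$ under the map
$$\Pi:f\otimes v\mapsto\pi(f)v,$$
and carries the quotient topology. Both spaces embed continuously into $\Hc$. By the closed graph theorem, every inclusion between them is therefore continuous.

We use the following form of Schmid's theorem; see \cite[Th.~2.12]{KaS} and \cite[Th.~1.2]{GKKS}.

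\begin{theorem}\label{thm schmid}
For every $r>0$ there exists $R>0$ such that $V_r^\omega\subset V_R^{\min}$.
\end{theorem}

\section{The associated variety and the growth of $K$-types}\label{sec AV}

The space $\gr V=\bigoplus_n V_n/V_{n-1}$ is a graded module over the symmetric algebra $S(\pf_\C)$, generated by $V_0$. We view $S(\pf_\C)$ as the polynomial ring of $\pf_\C$ by means of $(\cdot,\cdot)$. By definition, $\Ac(V)$ is the zero set of the annihilator of $\gr V$. It is a closed $K_\C$-invariant cone of nilpotent elements, and it is the same for every finite dimensional $K$-stable generating subspace \cite{V}.

\subsection{The moment map}
For $0\ne\zeta\in\pf_\C$ let
$$m(\zeta):=\frac{[\zeta,\zeta^*]}{\|\zeta\|^2}\in i\kf\,.$$
Invariance of the form gives $\la Z,m(\zeta)\ra=\la[Z,\zeta],\zeta\ra/\|\zeta\|^2$ for $Z\in\gf_\C$. Suppose that $\zeta=A+iX$ is nilpotent, with $A,X\in\pf$. Then $(\zeta,\zeta)=0$ and $[\zeta,\zeta^*]=-2i[A,X]$, so that
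\begin{equation}\label{AX}
\|A\|=\|X\|,\qquad\la A,X\ra=0,\qquad\|m(\zeta)\|=\frac{\|[A,X]\|}{\|A\|\,\|X\|}\,.
\end{equation}

We call $0\ne e\in\pf_\C$ a \emph{KS-element} if $(h,e,e^*)$ is an $\slf_2$-triple, where $h=[e,e^*]$. In that case $\|h\|^2=2\|e\|^2$, and hence
\begin{equation}\label{KS}
\|h\|=2\ell(e),\qquad\|m(e)\|=1/\ell(e).
\end{equation}
Every non-zero nilpotent $K_\C$-orbit in $\pf_\C$ contains a KS-element \cite{Se}.

\begin{lemma}\label{lemma ness}
If $0\ne\zeta\in\pf_\C$ is nilpotent, then $\|m(\zeta)\|\ge1/\ell(\zeta)$.
\end{lemma}

\begin{proof}
This is known \cite{N,SV}; we recall the argument. Let $(h,\zeta,f)$ be an $\slf_2$-triple. We can write $h=x\cdot h_0$, with $h_0=h_0^*$ and $x$ in the adjoint group of $\gf_\C$. Let $\gf_j\subset\gf_\C$ be the eigenspaces of $\ad h_0$. Decompose $x=uq$, with $u$ unitary and $q$ in the parabolic subgroup with Lie algebra $\bigoplus_{j\ge0}\gf_j$. Then $\zeta\in x\cdot\gf_2\subset u\cdot\bigoplus_{j\ge2}\gf_j$. The element $h_1=u\cdot h_0$ is self-adjoint, has norm $2\ell(\zeta)$, and satisfies $\la[h_1,\zeta],\zeta\ra\ge2\|\zeta\|^2$. Thus $2\le\la h_1,m(\zeta)\ra\le2\ell(\zeta)\|m(\zeta)\|$.
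\end{proof}

\subsection{$K$-types of the filtration $(V_n)$}

\begin{lemma}\label{lemma types}
There is a constant $C$ such that the following holds for all $n\in\N$.
\begin{enumerate}[\rm(i)]
\item Some $K$-type $\tau$ of $V_n/V_{n-1}$ satisfies $|\tau|\le n/\ell_++C$.
\item Every $K$-type $\tau$ of $V_n$ satisfies $|\tau|\le n/\ell_-+C$.
\item If $e\in\Ac(V)$ is a KS-element, then $[e,e^*]$ has an eigenvalue of modulus at least $2n-C$ on $V_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in\Ac(V)$ be a unit vector. By Nakayama's lemma the fiber of $\gr V$ at $\zeta$ is non-zero. Hence there is a unit vector $\lambda\in V_0^*$ such that the functional $q\otimes v\mapsto q(\zeta)\lambda(v)$ on $S(\pf_\C)\otimes V_0$ factors through $\gr V$. In degree $n$ this means that the unit vector $w_n=\zeta^{\otimes n}\otimes\lambda$ lies in the $K$-submodule
$$(V_n/V_{n-1})^*\subset\pf_\C^{\otimes n}\otimes V_0^*.$$
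For $T\in\kf$ we have $\|T\zeta^{\otimes n}\|^2=n\|[T,\zeta]\|^2+n(n-1)|\la T,m(\zeta)\ra|^2$. Therefore
$$\sum_i\|T_iw_n\|^2=n^2\|m(\zeta)\|^2+O(n).$$
The left side is an average of numbers $c_\tau$, with $\tau$ occurring in $V_n/V_{n-1}$. Assertion (i) follows from \eqref{KS} if we take for $\zeta$ a multiple of a KS-element with $\ell(\zeta)=\ell_+$. If $\zeta$ is a multiple of $e$, then $w_n$ is a sum of eigenvectors of $[e,e^*]$ with eigenvalues $2n+O(1)$. This gives (iii).

For (ii), let $\pf'\subset\pf_\C$ be the $K$-module spanned by $\Ac(V)$. Fix a Cartan subalgebra $\tf\subset\kf$ and regard weights as elements of $i\tf$. Let $\gamma$ be a weight of $\pf'$ of maximal norm. It is non-zero, since $\pf'$ contains a KS-element. Choose $\zeta\in\Ac(V)$ with a non-zero component $\zeta_\gamma$ of weight $\gamma$. Then
$$\zeta_\gamma=\lim_{s\to\infty}e^{-s\|\gamma\|^2}e^{s\ad\gamma}\zeta\in\Ac(V).$$
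For $Z\in i\kf$ the eigenvalues of $\ad Z$ on $\pf'$ are at most $\|Z\|\|\gamma\|$. Hence $\la Z,m(\zeta_\gamma)\ra\le\|Z\|\|\gamma\|$, with equality for $Z=\gamma$. It follows that $m(\zeta_\gamma)=\gamma$. As $[\gamma,\zeta_\gamma]=\|\gamma\|^2\zeta_\gamma$, a multiple of $\zeta_\gamma$ is a KS-element, and \eqref{KS} yields $\|\gamma\|\le1/\ell_-$.

Now choose a basis of weight vectors of $\pf_\C$ which contains a basis of the annihilator of $\pf'$. The basis vectors in the annihilator vanish on $\Ac(V)$, so they act nilpotently on $\gr V$. The other ones have weights of norm at most $\|\gamma\|$. Hence all weights of $V_n$ have norm at most $n\|\gamma\|+C$.
\end{proof}

\section{Reduction to matrix coefficients}

We regard each $\eta\in V[\tau]^*$ as a continuous functional on $\Hc$ which vanishes on the other $K$-types, and define
$$F_\eta:G\to V_0^*,\quad F_\eta(g)(v)=\eta(\pi(g)v),\qquad M_\eta(R):=\|F_\eta\|_{L^2(B_R)}.$$
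Thus $M_\eta(R)$ is the norm of the functional $\eta\circ\Pi$ on $L^2(B_R)\otimes V_0$. It is non-decreasing in $R$ and at most $C_R\|\eta\|$. It is positive for $\eta\ne0$, because $V_0$ generates $V$.

Consider a sequence of unit vectors $\eta_j\in V[\tau_j]^*$ with $|\tau_j|\to\infty$. By Helly's selection theorem, the limit
$$\Phi(R):=\lim_{j\to\infty}\frac{\log M_{\eta_j}(R)}{|\tau_j|}\in[-\infty,0]$$
exists for all $R>0$ along a subsequence. Any function $\Phi$ that arises in this way is called a \emph{profile} of $V$. Profiles are non-decreasing.

\begin{lemma}\label{lemma duality}
Let $r,R>0$.
\begin{enumerate}[\rm(i)]
\item If $V_r^\omega\subset V_R^{\min}$, then $\Phi(R)>-r$ for all profiles $\Phi$.
\item If there are $0<r'<r$ and $0<R'<R$ with $\Phi(R')>-r'$ for all profiles $\Phi$, then $V_r^\omega\subset V_R^{\min}$.
\item If $\Phi(R)\le-r$ for all profiles $\Phi$, then $V_R^{\min}\subset V_r^\omega$.
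\item If $V_R^{\min}\subset V_r^\omega$, then $\Phi(R')\le-r$ for all $R'<R$ and all profiles $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that for $R'<R$
\begin{equation}\label{smoothing}
\Pi:L^2(B_{R'})\otimes V_0\to V_R^{\min}\quad\text{is well defined and continuous.}
\end{equation}
Take an element of a Dirac sequence and convolve it on both sides with the measure on $K$ which projects $\Hc$ onto $V_0$. This yields $\vartheta\in C^\infty_{R-R'}(G)$ such that $\pi(\vartheta)$ restricts to an automorphism $S$ of $V_0$. Then $\pi(f)v=\pi(f*\vartheta)S^{-1}v$ for $v\in V_0$, and \eqref{smoothing} follows.

(i) The quotient of the $L^2$-norm is a continuous seminorm on $V_R^{\min}$. On $V_r^\omega$ it is therefore dominated by some $N_{r'}$ with $r'<r$. Hence every $v\in V[\tau]$ is of the form $\Pi f$ with $f\in C_R^\infty(G)\otimes V_0$ and $\|f\|_2\le Ce^{r'|\tau|}\|v\|$. It follows that
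\begin{equation}\label{lower}
\|\eta\|\le Ce^{r'|\tau|}M_\eta(R)\qquad(\tau\in\widehat K,\ \eta\in V[\tau]^*),
\end{equation}
and so $\Phi(R)\ge-r'$.

(ii) We claim that \eqref{lower} holds with $R'$ in place of $R$. If not, there are unit vectors $\eta_j\in V[\tau_j]^*$ with $e^{r'|\tau_j|}M_{\eta_j}(R')\to0$. Since $\eta\mapsto M_\eta(R')$ is a norm on each of the finite dimensional spaces $V[\tau]^*$, we have $|\tau_j|\to\infty$. This gives a profile with $\Phi(R')\le-r'$, a contradiction.

Let $v\in V_r^\omega$. By the claim and the Hahn-Banach theorem, there are $f_\tau\in L^2(B_{R'})\otimes V_0$ with $(\Pi f_\tau)_\tau=v_\tau$ and $\|f_\tau\|_2\le Ce^{r'|\tau|}\|v_\tau\|$. After projecting $f_\tau$ to its left $K$-type $\tau$ we have $\Pi f_\tau=v_\tau$. The series $f=\sum f_\tau$ converges in $L^2$, and $v=\Pi f$ lies in $V_R^{\min}$ by \eqref{smoothing}.

(iii) Arguing by contradiction as in (ii), we find $M_\eta(R)\le C_{r'}e^{-r'|\tau|}\|\eta\|$ for every $r'<r$. Hence $\|(\Pi f)_\tau\|\le C_{r'}e^{-r'|\tau|}\|f\|_2$ for $f\in C_R^\infty(G)\otimes V_0$. Thus $N_{r''}(\Pi f)<\infty$ for all $r''<r$.

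(iv) By \eqref{smoothing} we have $N_{r'}(\Pi f)\le C\|f\|_2$ on $L^2(B_{R'})\otimes V_0$ for each $r'<r$. Hence $M_\eta(R')\le Ce^{-r'|\tau|}\|\eta\|$.
\end{proof}

\section{A Carleman estimate}\label{sec carleman}

This section is devoted to the following proposition, which contains all the analysis that we need. For $x=0$ the expression $x\coth(tx)$ stands for $1/t$.

\begin{prop}\label{prop contact}
Let $\Phi$ be a profile and $\varphi:(0,\infty)\to\R$ a smooth function with $\varphi'>0$. Assume that there are $0<R_1<R_2<R_3$ with
\begin{equation}\label{bump}
(\Phi-\varphi)(R_2)>\max\big\{(\Phi-\varphi)(R_1),\,(\Phi-\varphi)(R_3)\big\}.
\end{equation}
Then there exist $t>0$ and a finitely supported probability measure $\nu$ on $[0,\infty)$ such that
\begin{align}
\int x^2\,d\nu(x)&\ge\ell_+^{-2},\label{c1}\\
\varphi'(t)^2\int\sinh^2(tx)\,d\nu(x)&=1,\label{c2}\\
\varphi''(t)+\varphi'(t)\int x\coth(tx)\,d\nu(x)&\ge0.\label{c3}
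\end{align}
\end{prop}

\subsection{The differential equations}
Since $F_\eta(gk)=k^{-1}F_\eta(g)$, we may view $F_\eta$ as the function $Y\mapsto F_\eta(\exp Y)$ on $\pf$. Up to bounded factors depending on $R$, the number $M_\eta(R)$ is its norm in $L^2(\{\|Y\|\le R\})$ for Lebesgue measure. Let
$$D(Y):=\frac{\sinh\ad Y}{\ad Y}\Big|_{\pf}\qquad(Y\in\pf).$$
This is a positive definite symmetric operator with $D(Y)Y=Y$. By the formula for the differential of $\exp$, the right derivative along $Z\in\pf$ is given in these coordinates by $\partial_{D(Y)^{-1}Z}$ plus a term of order zero. Right derivatives along $\kf$ have order zero. In this subsection principal symbols are normalized so that $\partial_Z$ has symbol $(Z,\xi)$, with $\xi\in\pf$.

Choose homogeneous polynomials $q_0,\dots,q_N$ in the annihilator of $\gr V$ whose common zero set is $\Ac(V)$, and let $d_k$ be their degrees. We may take $q_0(\zeta)=(\zeta,\zeta)$, because its symmetrization commutes with $K$ and hence preserves $V_0$. The symmetrization of $q_k$ maps $V_0$ into $\U_{d_k-1}(\gf)V_0$. Consequently there are matrix differential operators $Q_k$ on $\pf$, of order $d_k$ and independent of $\eta$, such that
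\begin{equation}\label{Qk}
Q_kF_\eta=0,\qquad Q_k\text{ has the scalar principal symbol }q_k(D(Y)^{-1}\xi).
\end{equation}
In particular $Q_0$ is elliptic.

The left derivative along $T\in\kf$ is $\partial_{[T,Y]}$ plus a term of order zero. Hence the Casimir element of $K$ gives a second order operator $Q_K$, independent of $\eta$, such that for $\eta\in V[\tau]^*$
\begin{equation}\label{QK}
(Q_K+c_\tau)F_\eta=0,\qquad Q_K\text{ has the scalar principal symbol }\|[Y,\xi]\|^2.
\end{equation}

\subsection{Construction of a quasi-mode}
Let $(\eta_j)$ be a sequence defining $\Phi$, and put $\hbar=\hbar_j=1/|\tau_j|$. We write $Y=tH$ with $t=\|Y\|$, and regard $\varphi$ as a radial function on $\pf\setminus\{0\}$. By \eqref{bump} we can choose $\delta>0$ such that $R_1>2\delta$, $R_3-2\delta>R_2$ and
\begin{equation}\label{gap}
\Phi(R_i)-\varphi(R_i-2\delta)<\Phi(R_2)-\varphi(R_2)\qquad(i=1,3).
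\end{equation}
Let $\chi$ be a smooth radial function which is supported in $R_1-2\delta\le t\le R_3-\delta$ and equals $1$ for $R_1-\delta\le t\le R_3-2\delta$. Set
$$w_j:=\chi e^{-\varphi/\hbar}F_{\eta_j}.$$
As $\varphi$ is increasing, \eqref{bump} implies $\Phi(R_2)>\Phi(R_1)$. Integration over $R_1\le t\le R_2$ therefore gives
\begin{equation}\label{mass}
\liminf_{j\to\infty}\hbar\log\|w_j\|_2\ge\Phi(R_2)-\varphi(R_2).
\end{equation}

The derivatives of $\chi$ are supported in the two shells $R_i-2\delta\le t\le R_i-\delta$, $i=1,3$. On the $i$-th shell, interior estimates for the fixed elliptic operator $Q_0$ bound each derivative of $F_{\eta_j}$ by a constant times $M_{\eta_j}(R_i)$. Moreover $e^{-\varphi/\hbar}\le e^{-\varphi(R_i-2\delta)/\hbar}$ there. By \eqref{gap} and \eqref{mass}, every Sobolev norm of $e^{-\varphi/\hbar}[Q,\chi]F_{\eta_j}$ is thus exponentially small compared to $\|w_j\|_2$, for each fixed differential operator $Q$.

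Put $u_j=w_j/\|w_j\|_2$ and
$$P_k:=\hbar^{d_k}e^{-\varphi/\hbar}Q_ke^{\varphi/\hbar},\qquad P_K:=\hbar^2e^{-\varphi/\hbar}Q_Ke^{\varphi/\hbar}+1.$$
From \eqref{Qk}, \eqref{QK} and $\hbar^2c_{\tau_j}=1+O(\hbar)$ we obtain
\begin{equation}\label{quasi}
P_ku_j=O(\hbar^\infty)\ \text{ in every Sobolev norm},\qquad\|P_Ku_j\|_2=O(\hbar).
\end{equation}

These are semiclassical differential operators, that is, polynomials in $\hbar$ and $\frac\hbar i\partial$ with smooth matrix coefficients. Their semiclassical principal symbols are obtained by replacing $\frac\hbar i\partial$ by $\xi$ and then $\hbar$ by $0$. Write
$$X:=D(Y)^{-1}\xi,\qquad\zeta:=\varphi'(t)H+iX.$$
Since $[Y,H]=0$ and $[Y,\xi]=\sinh(t\ad H)X$, the symbols of $P_k$ and $P_K$ are
\begin{equation}\label{symbols}
q_k(\zeta)\qquad\text{and}\qquad1-\|\sinh(t\ad H)X\|^2.
\end{equation}

\subsection{Proof of Proposition \ref{prop contact}}
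The $u_j$ are supported in a fixed compact subset of $\pf\setminus\{0\}$, and $P_0$ is elliptic for large $\xi$. By \eqref{quasi}, $\|(\hbar\partial)^\alpha u_j\|_2$ is therefore bounded for every multi-index $\alpha$. After passing to a subsequence, there is a probability measure $\mu$ on $(\pf\setminus\{0\})\times\pf$ such that
\begin{equation}\label{defect}
\la Pu_j,u_j\ra\to\int p\,d\mu
\end{equation}
for every semiclassical differential operator $P$ with scalar principal symbol $p$. Indeed, $\mu$ is the sum of the semiclassical defect measures of the components of $u_j$. Its existence for compactly supported symbols is \cite[Th.~5.2]{Z}. The bounds just mentioned exclude loss of mass and allow symbols that are polynomial in $\xi$.

Applying \eqref{defect} to $P_k^*P_k$ and $P_K^*P_K$, we see that the symbols \eqref{symbols} vanish on $\supp\mu$. With \eqref{AX} we conclude that on $\supp\mu$
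\begin{equation}\label{char}
\zeta\in\Ac(V),\quad\|X\|=\varphi'(t),\quad\la H,X\ra=0,\quad\|\sinh(t\ad H)X\|=1.
\end{equation}

Next let $\sigma=\la H,\xi\ra=\la H,X\ra$. The symbol of $P_0$ is $a+ib$, where
$$a=\varphi'(t)^2-\|X\|^2,\qquad b=2\varphi'(t)\sigma.$$
Let $\mathbf a$ and $\mathbf b$ be formally self-adjoint scalar semiclassical differential operators with these symbols. Then $P_0-\mathbf a-i\mathbf b$ is $\hbar$ times a semiclassical differential operator, and so
$$O(\hbar^2)=\|(\mathbf a+i\mathbf b)u_j\|_2^2=\|\mathbf au_j\|_2^2+\|\mathbf bu_j\|_2^2+\la i[\mathbf a,\mathbf b]u_j,u_j\ra.$$
The operator $\frac i\hbar[\mathbf a,\mathbf b]$ has the symbol $-\{b,a\}$, where $\{b,\cdot\}=\partial_\xi b\cdot\partial_Y-\partial_Yb\cdot\partial_\xi$. Dividing by $\hbar$ and using \eqref{defect}, we find $\int\{b,a\}\,d\mu\ge0$. We fix a point $(Y,\xi)\in\supp\mu$ at which $\{b,a\}\ge0$.

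At this point $\sigma=0$. Hence $\{b,\cdot\}$ is $2\varphi'(t)$ times the derivative in the direction
$$\dot Y=H,\qquad\dot\xi=-\xi/t.$$
In this direction $\dot t=1$, while $H$ and $t\xi$ are stationary. Decompose $\xi=\sum_x\xi_x$ and $X=\sum_xX_x$ into eigenvectors of $(\ad H)^2$ with eigenvalues $x^2$, where $x\ge0$. Then $X_x=\frac x{\sinh(tx)}\,t\xi_x$, and therefore $\dot X_x=-x\coth(tx)X_x$. We arrive at
\begin{equation}\label{bracket}
0\le\{b,a\}=4\varphi'(t)\Big(\varphi'(t)\varphi''(t)+\sum_xx\coth(tx)\|X_x\|^2\Big).
\end{equation}

Let $\nu$ be the measure which gives mass $\|X_x\|^2/\|X\|^2$ to $x$. As $\|X\|=\varphi'(t)$, inequality \eqref{bracket} is \eqref{c3}, and the last identity in \eqref{char} is \eqref{c2}. Finally, \eqref{AX} and Lemma \ref{lemma ness} give
$$\int x^2\,d\nu=\frac{\|[H,X]\|^2}{\|X\|^2}=\|m(\zeta)\|^2\ge\ell_+^{-2}.$$
This proves the proposition.\qed

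\section{Estimates in one variable}

We now apply Proposition \ref{prop contact} to perturbations of $-\psi_\ell$. Throughout this section $\Phi$ is a profile of $V$.

\begin{prop}\label{prop monotone}
The function $\Phi+\psi_{\ell_+}$ is non-increasing.
\end{prop}

\begin{proof}
Suppose that $(\Phi+\psi_{\ell_+})(R_2)>(\Phi+\psi_{\ell_+})(R_1)$ for some $R_1<R_2$. Let $\varphi(t)=-\psi_{\ell_+}(t)+\epsilon t$, with $\epsilon>0$ so small that $(\Phi-\varphi)(R_2)>(\Phi-\varphi)(R_1)$. As $\Phi\le0$, condition \eqref{bump} holds for large $R_3$. Let $t$ and $\nu$ be as in Proposition \ref{prop contact}.

The function $\sinh^2(tx)$ is a power series in $x^2$ with positive coefficients, and so it is convex and increasing in $x^2$. By Jensen's inequality, \eqref{c1} and \eqref{c2},
$$\varphi'(t)^{-2}=\int\sinh^2(tx)\,d\nu\ge\sinh^2(t/\ell_+).$$
This contradicts $\varphi'(t)=1/\sinh(t/\ell_+)+\epsilon$.
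\end{proof}

\begin{prop}\label{prop three}
For all $\ell>0$ and $0<R_1<R_2<R_3$ one has
$$(\Phi+\psi_\ell)(R_2)\le\max\big\{(\Phi+\psi_\ell)(R_1),\,(\Phi+\psi_\ell)(R_3)\big\}.$$
In particular, if $\Phi(R_1)\le-\psi_\ell(R_1)$, then $\Phi\le-\psi_\ell$ on $[R_1,\infty)$.
\end{prop}

\begin{proof}
Suppose that the inequality fails. For $\epsilon>0$ let $y(t)=t/\ell+\epsilon t^2$, and let $\varphi$ be a primitive of $1/\sinh y(t)$. If $\epsilon$ is small, then \eqref{bump} holds. Let $t$ and $\nu$ be as in Proposition \ref{prop contact}. Then \eqref{c2} and \eqref{c3} read
$$\int\sinh^2(tx)\,d\nu=\sinh^2y(t),\qquad ty'(t)\coth y(t)\le\int tx\coth(tx)\,d\nu.$$

The expansion
$$s\coth s=1+\sum_{k\ge1}\frac{2s^2}{s^2+k^2\pi^2}$$
shows that $s\coth s$ is a concave increasing function of $s^2$. Moreover $s^2$ is a concave function of $\sinh^2s$. Hence $s\coth s$ is a concave function of $\sinh^2s$, and Jensen's inequality gives
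$$\int tx\coth(tx)\,d\nu\le y(t)\coth y(t).$$
Thus $ty'(t)\le y(t)$, whereas $ty'(t)-y(t)=\epsilon t^2>0$. This contradiction proves the inequality. For the last assertion let $R_3\to\infty$, and use $\Phi\le0$ and $\psi_\ell(R_3)\to0$.
\end{proof}

As a consequence we obtain a Schwarz lemma for matrix coefficients.

\begin{lemma}\label{lemma schwarz}
Suppose that $\Phi$ is defined by a sequence $\eta_j\in V[\tau_j]^*$ such that $\eta_j$ vanishes on $V_{n_j-1}$, where $\liminf n_j/|\tau_j|\ge\ell>0$. Then $\Phi\le-\psi_\ell$.
\end{lemma}

\begin{proof}
The space $V_0$ is finite dimensional and consists of analytic vectors. Hence there are $C,c>0$ such that $\|Y^kv\|\le Ck!\,(\|Y\|/c)^k\|v\|$ for all $Y\in\pf$, $v\in V_0$ and $k\ge0$. The terms of degree less than $n_j$ in the Taylor series of $F_{\eta_j}$ vanish, and therefore
$$\|F_{\eta_j}(\exp Y)\|\le2C(\|Y\|/c)^{n_j}\qquad(\|Y\|\le c/2).$$
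It follows that $\Phi(R)\le\ell\log(R/c)$ for $R\le c/2$.

Let $0<\ell'<\ell$. As $R\to0$ we have $-\psi_{\ell'}(R)=\ell'\log R+O(1)$. Hence $\Phi(R_1)\le-\psi_{\ell'}(R_1)$ for all small $R_1$. By Proposition \ref{prop three}, $\Phi\le-\psi_{\ell'}$ everywhere. Now let $\ell'\to\ell$.
\end{proof}

\section{The analytic inclusion}

\begin{prop}\label{prop lower}
Every profile satisfies $\Phi\ge-\psi_{\ell_+}$, and $-\psi_{\ell_+}$ is itself a profile.
\end{prop}

\begin{proof}
Theorem \ref{thm schmid} and Lemma \ref{lemma duality}(i) show that $\Phi(R)\to0$ as $R\to\infty$. Hence $\Phi+\psi_{\ell_+}$ tends to $0$ at infinity. By Proposition \ref{prop monotone} it is non-negative.

For the second assertion, let $\tau_n$ be a $K$-type of $V_n/V_{n-1}$ as in Lemma \ref{lemma types}(i). Each $K$-type occurs in only finitely many of these quotients, so $|\tau_n|\to\infty$. As $V[\tau_n]\not\subset V_{n-1}$, there is a unit vector $\eta_n\in V[\tau_n]^*$ which vanishes on $V_{n-1}$. We have $\liminf n/|\tau_n|\ge\ell_+$. By Lemma \ref{lemma schwarz}, a profile obtained from $(\eta_n)$ is at most $-\psi_{\ell_+}$, and hence equal to it.
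\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
The condition in the theorem says that $r>\psi_{\ell_+}(R)$. If it holds, choose $r'<r$ and $R'<R$ with $r'>\psi_{\ell_+}(R')$. By Proposition \ref{prop lower}, all profiles satisfy $\Phi(R')>-r'$. Lemma \ref{lemma duality}(ii) then gives $V_r^\omega\subset V_R^{\min}$.

Conversely, if this inclusion holds, then Lemma \ref{lemma duality}(i) for the profile $-\psi_{\ell_+}$ gives $r>\psi_{\ell_+}(R)$.
\end{proof}

\section{The geometric inclusion}

To show that the condition in Theorem \ref{thm geom} is necessary, we first prove a rough bound for large $R$. Proposition \ref{prop three} will turn it into the exact bound for all $R$.

\begin{lemma}\label{lemma rough}
There is a constant $C$ such that for all $r,R>0$ the inclusion $V_{R+1}^{\min}\subset V_r^\omega$ implies $r\le Ce^{-R/\ell_-}$.
\end{lemma}

\begin{proof}
Choose a KS-element $e\in\Ac(V)$ with $\ell(e)=\ell_-$, and set
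$$T=i[e,e^*]\in\kf,\qquad Y=e+e^*\in\pf.$$
Then $\|T\|=\|Y\|=2\ell_-$ and $(\ad Y)^2T=4T$. The element $g=\exp(RY/2\ell_-)$ and its inverse lie in $B_R$, and
\begin{equation}\label{cosh}
\Ad(g)T+\Ad(g^{-1})T=2\cosh(R/\ell_-)\,T.
\end{equation}
By Lemma \ref{lemma types}(ii) and (iii) there are unit vectors $v_n\in V[\tau_n]$ such that $\|Tv_n\|\ge2n-O(1)$ and $L_n:=|\tau_n|\le n/\ell_-+O(1)$. Hence $L_n\to\infty$ and
\begin{equation}\label{Tv}
\liminf_{n\to\infty}\|Tv_n\|/L_n\ge\|T\|.
\end{equation}

By Theorem \ref{thm main} we can fix $r_1$, depending only on $V$, with $V_{r_1}^\omega\subset V_1^{\min}$. Assume that $V_{R+1}^{\min}\subset V_r^\omega$. As $gB_1\subset B_{R+1}$, the operator $\pi(g)$ maps $V_{r_1}^\omega$ continuously into $V_r^\omega$. Thus
$$N_{r/2}(\pi(g)v_n)=O(e^{r_1L_n})\qquad(n\to\infty).$$
Put $\Lambda=4r_1/r$ and fix $d\in\N$. For $|\tau|>\Lambda L_n$ we have $|\tau|^d\le C'e^{r|\tau|/2}e^{-r_1L_n}$, with $C'$ independent of $n$ and $\tau$. These $K$-types therefore make a bounded contribution to $T^d\pi(g)v_n$. On the sum of the other $K$-types the norm of $T$ is at most $\Lambda L_n\|T\|$. Hence
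$$\|T^d\pi(g)v_n\|\le\|\pi(g)\|\,(\Lambda L_n\|T\|)^d+O(1).$$

With $X=\Ad(g^{-1})T$ this gives
$$a_d:=\limsup_{n\to\infty}L_n^{-d}\|X^dv_n\|\le\|\pi(g^{-1})\|\,\|\pi(g)\|\,(\Lambda\|T\|)^d.$$
From \eqref{interpol} we have $a_d^2\le a_{2d}$. Thus $a_1\le a_d^{1/d}$ whenever $d$ is a power of $2$, and in the limit $a_1\le\Lambda\|T\|$. The same bound holds with $g^{-1}$ in place of $g$. Now \eqref{cosh} and \eqref{Tv} yield $\cosh(R/\ell_-)\le\Lambda$, so that $r\le8r_1e^{-R/\ell_-}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm geom}]
The condition in the theorem says that $r\le\psi_{\ell_-}(R)$. By Lemma \ref{lemma types}(ii), every $\eta\in V[\tau]^*$ vanishes on $V_n$ for $n<\ell_-(|\tau|-C)$. Hence Lemma \ref{lemma schwarz} gives $\Phi\le-\psi_{\ell_-}$ for all profiles. The condition is therefore sufficient, by Lemma \ref{lemma duality}(iii).

Suppose now that $V_{R_0}^{\min}\subset V_{r_0}^\omega$ with $r_0>\psi_{\ell_-}(R_0)$. Choose $R_1<R_0$ and $\ell>\ell_-$ such that $r_0\ge\psi_\ell(R_1)$. By Lemma \ref{lemma duality}(iv), every profile satisfies $\Phi(R_1)\le-\psi_\ell(R_1)$. By Proposition \ref{prop three}, it then satisfies $\Phi\le-\psi_\ell$ on $[R_1,\infty)$. For all $R\ge R_1$, Lemma \ref{lemma duality}(iii) and \eqref{psi} now give
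$$V_{R+1}^{\min}\subset V_r^\omega\qquad\text{with}\quad r=\psi_\ell(R+1)\ge2\ell e^{-(R+1)/\ell}.$$
As $\ell>\ell_-$, this contradicts Lemma \ref{lemma rough} for large $R$.
\end{proof}

\appendix
\section{The numbers $\ell_\pm$}\label{app}

\subsection{Proof of Corollary \ref{cor uniform}}
Let $\mathcal N$ be the nilpotent cone of $\pf_\C$. We use three results of Kostant and Rallis \cite{KR}. The principal nilpotent elements are dense in $\mathcal N$. The neutral elements of their $\slf_2$-triples are conjugate to $2\rho^\vee$. Finally, if $I\subset S(\pf_\C)$ is the ideal generated by the $K$-invariants of positive degree, then $I$ has zero set $\mathcal N$, and $S(\pf_\C)/I$ has the same $K$-multiplicities as $L^2(K/M)$, where $M=Z_K(\af)$.

By density and Lemma \ref{lemma ness} we have $\|m\|\ge1/\|\rho^\vee\|$ on $\mathcal N\setminus\{0\}$. By \eqref{AX} we also have $\|m\|\le\|\beta\|$ there. Evaluation at KS-elements gives
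$$1/\|\beta\|\le\ell(\zeta)\le\|\rho^\vee\|\qquad(0\ne\zeta\in\mathcal N).$$
The upper bound is attained at the principal elements. The lower bound is attained in the complexification of a $\theta$-stable $\slf(2,\R)$ attached to $\beta$, since $\|\beta^\vee\|=2/\|\beta\|$. As $\psi_\ell$ increases with $\ell$, the two inclusions follow from Theorems \ref{thm geom} and \ref{thm main}.

Let $V$ be a spherical principal series module generated by its $K$-fixed vector. For the filtration defined by this vector, $\gr V$ is a quotient of $S(\pf_\C)/I$ with the same $K$-multiplicities. Hence $\gr V=S(\pf_\C)/I$ and $\Ac(V)=\mathcal N$. Thus $\ell_-=1/\|\beta\|$ and $\ell_+=\|\rho^\vee\|$.\qed

For example, if $G=\operatorname{SL}(n,\R)$, then these modules have $\ell_-=\sqrt n$ and $\ell_+=n\sqrt{(n^2-1)/6}$.

\subsection{Real rank one}
Let $\gf$ be simple of real rank one, with indivisible positive root $\alpha$. For a KS-element $e$, the element $e+e^*\in\pf$ has norm $2\ell(e)$, and $2$ is an eigenvalue of $\ad(e+e^*)$. Hence $1/\ell(e)$ is the norm of a restricted root.

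If $2\alpha$ is not a root, then $\ell_-=\ell_+=1/\|\alpha\|$ for all infinite dimensional $V$. For $\gf=\mathfrak{so}(1,n)$ this number is $\sqrt{2(n-1)}$. The two thresholds then coincide, and with $r_*=\psi_{1/\|\alpha\|}(R)$ we obtain
$$\bigcup_{r>r_*}V_r^\omega\ \subset\ V_R^{\min}\ \subsetneq\ V_{r_*}^\omega\,.$$

If $2\alpha$ is a root, the thresholds depend on $V$. For $G=\operatorname{SU}(1,n)$ with $n\ge2$, the modules in Corollary \ref{cor uniform} have $\ell_-=1/(2\|\alpha\|)$ and $\ell_+=1/\|\alpha\|$. The associated variety of a holomorphic discrete series module contains only one non-zero orbit, which is minimal, and there $\ell_-=\ell_+=1/(2\|\alpha\|)$.

\end{document}
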